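# Tensor categories from arbitrary measures, and pre-Tannakian categories of arbitrary growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harman and Snowden embed the category Perm(G;μ) of an oligomorphic group into a rigid abelian tensor category when the measure μ is quasi-regular and nilpotents have trace zero. We show that the trace condition alone is necessary and sufficient for a faithful embedding, and that finite length cannot be required of the target. We then construct pre-Tannakian categories whose growth exceeds any prescribed function, in every characteristic. In characteristic 0 they can be taken to be weak abelian envelopes of a single category Perm(G;μ).

## 1. Introduction

A *tensor category* is a k-linear additive symmetric monoidal category, and a *tensor functor* is k-linear and symmetric monoidal. A tensor category is *pre-Tannakian* if it is rigid and abelian, its objects have finite length ℓ, its Hom spaces are finite-dimensional, and End(𝟙)=k. A *weak abelian envelope* of a tensor category is a fully faithful tensor functor to a pre-Tannakian category in which every object is a subquotient of an object in the image.

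Let G be a pro-oligomorphic group with a measure μ valued in a field k. The category Perm(G;μ) of [HS1] has an object C(X) for each finitary G-set X. Its morphisms are invariant matrices, and tr A = ∫A(x,x)dx. Consider the condition

**(Nil)** For every open subgroup U, nilpotent endomorphisms in Perm(U;μ) have trace zero.

It holds whenever char k > 0, and whenever μ has property (P) [HS1, §7.4].

### Previous results

**Existence.** The main theorem of [HS1] (Theorem 13.2 and §13.3) gives a pre-Tannakian abelian envelope of Perm(G;μ) when μ is quasi-regular and satisfies (P). One may replace (P) by (Nil); see also [HS3].

Without quasi-regularity, embeddings were known for special families:

- the symmetric group in characteristic p [Ha];
- the Delannoy categories [CHS, CS];
- certain categories with a triangular structure [FG].

Coulembier and Snowden call the general case a major outstanding problem [CS]. A universal envelope need not exist [CHS]. As far as I know, the only known obstruction to embedding Perm(G;μ) in a pre-Tannakian category was a nilpotent of nonzero trace.

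**Growth.** The chief application in [HS1] is to produce pre-Tannakian categories in which ℓ(X^{⊗n}) grows super-exponentially. The fastest growth I know of is roughly exp(cn²) in characteristic p (Kriz [Kr]) and exp(exp(cn²)) in characteristic 0 (Snowden [Sn]). Snowden asked whether there is a universal upper bound. Kriz has also constructed non-abelian rigid categories of arbitrary growth, but they do not embed in pre-Tannakian categories [Sn, Remark 1.3].

### New results

The first theorem removes quasi-regularity from the embedding problem.

**Theorem A.** *For any pro-oligomorphic G and any measure μ valued in a field k, the following are equivalent.*

1. *μ satisfies (Nil).*
2. *For each finite set of objects of Perm(G;μ), some tensor functor to a semisimple pre-Tannakian category is injective on morphisms between these objects.*
3. *Perm(G;μ) has a faithful tensor functor to a rigid abelian tensor category in which End(𝟙) is a field.*

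*In particular, (2) and (3) hold for every measure in positive characteristic and for every measure with property (P).*

The target in (3) may have objects of infinite length. This cannot be avoided.

**Theorem B.** *Let char k = p, and let G = ⋃GLₙ(𝔽ₚ) act on the direct sum of its standard module and the restricted dual. Then G has a k-valued measure. For every such measure, Perm(G;μ) has no faithful additive functor to an abelian category whose objects have finite length.*

So the existence problem for weak abelian envelopes [HS2, §1.5(b)] has a negative answer even for measures with property (P).

The last two theorems answer Snowden's question. Let f: ℕ→ℕ be arbitrary.

**Theorem C.** *Let char k = 0 and t∈k, and let 𝔖 be the infinite symmetric group acting on Ω. Then Perm(𝔖;μₜ) has a weak abelian envelope in which ℓ(C(Ω)^{⊗n}) ≥ f(n) for all n≥3.*

These categories are discrete in the sense of [HS2], since the étale algebra C(Ω) generates them. Diagonalizing over f gives uncountably many inequivalent weak abelian envelopes, even when μₜ is regular.

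**Theorem D.** *Over every finite field there is a pre-Tannakian category with an object X such that ℓ(X^{⊗n}) ≥ f(n) for all n≥3.*

The functor in Theorem A is not claimed to be full. The categories in Theorems C and D are not claimed to be semisimple, so the growth question for semisimple categories is not settled here.

### Methods and credit

Theorem A combines Deligne's use of ultraproducts (see [Ha]) with restriction followed by semisimplification. The latter functors were used in [EH] for classical groups at t=0.

For Theorems C and D we adjoin arbitrarily many generic multilinear forms of *odd* degree to an object. The arguments of such a form cannot be split into two equal halves, and this forces a triangular structure in the sense of [SS]. Passing from a triangular structure to an abelian tensor category follows an idea of [FG, CS]; §4 proves the version we need. Generic forms also underlie the algebraic-oligomorphic groups of [HS4]. The weight argument in §6 is of the kind used in [HL].

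## 2. Proof of Theorem A

**(1)⇒(2).** Let U be an open subgroup. In the Karoubi envelope of Perm(U;μ), call a morphism A *negligible* if tr(BA)=0 for all B. These morphisms form a tensor ideal. Let 𝒮_U be the quotient.

By (Nil), the Jacobson radical of every endomorphism algebra is negligible. So the endomorphism algebras of 𝒮_U are finite-dimensional and semisimple. Idempotents lift, so 𝒮_U is a semisimple pre-Tannakian category (this is standard; see [AK]). Restriction gives a tensor functor F_U: Perm(G;μ)→𝒮_U.

Given finitary G-sets X and Y, choose representatives (yᵢ,xᵢ) of the finitely many G-orbits on Y×X. Let U be an open subgroup fixing all of them. The indicator function Bᵢ of the point (xᵢ,yᵢ) is a U-invariant matrix. For A: C(X)→C(Y) we have

$$\operatorname{tr}(B_iA)=A(y_i,x_i).$$

If F_U(A)=0, all these entries vanish, so A=0 by G-invariance. Intersecting finitely many such subgroups gives (2).

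**(2)⇒(3).** Choose a functor as in (2) for each finite set of isomorphism classes of objects. Take an ultrafilter on this directed set that contains all final segments. The ultraproduct of the targets is rigid and abelian, and End(𝟙) is an ultrapower of k. The induced tensor functor is faithful.

**(3)⇒(1).** In any rigid abelian tensor category, a nilpotent endomorphism a of an object M has trace zero. Indeed, put Mᵢ=ker aⁱ. Since ⊗ is exact, the map 𝟙→M⊗M^∨ corresponding to a factors through ΣMᵢ⊗(M/Mᵢ)^∨, which evaluation kills.

Let F: Perm(G;μ)→𝒯 be as in (3), and let A be a nilpotent U-invariant matrix on a finitary U-set X. Put Z=G/U and X′=G×^U X, with projection π: X′→Z. Transport A to each fibre of π, obtaining a G-invariant matrix A′. Define a matrix on X′×Z by

$$\tilde A((x,z),(y,z'))=\begin{cases}A'(x,y)&\text{if } z=z'=\pi(x)=\pi(y),\\0&\text{otherwise.}\end{cases}$$

This is a nilpotent endomorphism of the free C(Z)-module C(X′)⊗C(Z). Its trace over C(Z) is tr(A)·id.

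The commutative algebra B=F(C(Z)) is separable, so every B-module in 𝒯 is a summand of a free one. Hence B-modules form a rigid abelian tensor category. Applying the first paragraph to F(Ã) gives tr(A)·id_B=0. Since F is faithful, B≠0, and so tr A=0. ∎

## 3. Proof of Theorem B

By [HS1, §§15.4, 15.6], the ring Θ(G) carrying the universal measure consists of the h∈ℚ[x] such that h((pⁿ−1)/(p−1))∈ℤ for all large n. Reducing these values modulo p and taking an ultralimit gives a homomorphism Θ(G)→𝔽ₚ. So a measure exists.

Fix any k-valued measure. Let V be the standard module and V_* its restricted dual. For d,e≥1 define

$$a_d:C(V_*^d)\to C(V),\qquad a_d(v;\varphi_1,\dots,\varphi_d)=\prod_j\varphi_j(v)\in\mathbb F_p\subset k,$$

$$b_e:C(V)\to C(V^e),\qquad b_e=\sum_{S\subset[e]}(-1)^{e-|S|}\sigma_S^*,$$

where σ_S(v₁,…,v_e)=Σ_{i∈S}vᵢ. By inclusion–exclusion,

$$(b_ea_d)(v_1,\dots,v_e;\varphi_1,\dots,\varphi_d)=\sum_{g:[d]\twoheadrightarrow[e]}\ \prod_j\varphi_j(v_{g(j)}).$$

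This vanishes for d<e. For d=e it takes the value 1 when φⱼ(vᵢ)=δᵢⱼ.

Let F be a faithful additive functor to an abelian category, and put I_d=Σ_{j≤d} im F(aⱼ). The map F(b_d) kills I_{d−1} but not I_d. So I₁⊊I₂⊊⋯, and F(C(V)) has infinite length. ∎

## 4. A gluing lemma

Let 𝒦 be an idempotent complete k-linear rigid tensor triangulated category with exact duality. Suppose it is the union of thick subcategories 0=𝒦₋₁⊂𝒦₀⊂𝒦₁⊂⋯, each stable under duality. For each n≥0, suppose we are given the following.

- The category ℬₙ of finite-dimensional modules over a finite-dimensional algebra of finite global dimension.
- An exact functor J: Dᵇ(ℬₙ)→𝒦ₙ whose image, together with 𝒦ₙ₋₁, generates 𝒦ₙ as a thick subcategory. We require that J(ℬₙ) is closed under duals, that ℬ₀=Vec, and that J(k)=𝟙.
- A family of objects Z∈ℬₙ such that every injective is a summand of a finite sum of them, with morphisms JZ→∇(Z) in 𝒦.

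Assume the following.

**(G1)** The cone of JZ→∇(Z) lies in 𝒦ₙ₋₁.

**(G2)** Hom(𝒦ₙ₋₁,∇(Z))=0, and the induced map Extⁱ(P,Z)→Hom(JP,∇(Z)[i]) is bijective for all P∈ℬₙ and i∈ℤ.

Let 𝒦^{≥0} be the closure of all the objects ∇(Z) under extensions, summands and [−1]. Let 𝒦^{≤0} consist of the duals of its objects.

**Lemma 4.1.** *This is a bounded t-structure. Its heart has finite length objects and finite-dimensional Hom spaces. If ∇(Z)⊗∇(Z′)∈𝒦^{≥0} for all Z and Z′, then the heart is pre-Tannakian.*

*Proof.* Let q: 𝒦ₙ→𝒦ₙ/𝒦ₙ₋₁ be the quotient functor. By (G1) and (G2), qJ is bijective on Hom(P,Z[i]). The objects Z generate Dᵇ(ℬₙ) as a thick subcategory, so qJ is fully faithful. Its image is thick and generates the quotient, so qJ is an equivalence. We use it to identify the quotient with Dᵇ(ℬₙ).

The right orthogonal of 𝒦ₙ₋₁ in 𝒦ₙ is idempotent complete and contains the ∇(Z). The functor q is fully faithful on it, hence an equivalence on it. So q has a fully faithful right adjoint j_*, with j_*Z=∇(Z). By duality it also has a left adjoint j_!. Thus we have a recollement.

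Inductively glue the t-structure on 𝒦ₙ₋₁ to the standard one on Dᵇ(ℬₙ) [BBD, 1.4.10]. The result is bounded and restricts to the given t-structure on 𝒦ₙ₋₁. Its nonnegative part is generated under extensions by that of 𝒦ₙ₋₁ and by j_*D^{≥0}. Since objects of ℬₙ have finite injective resolutions, the union of these parts is 𝒦^{≥0}. Duality preserves ℬₙ and exchanges j_* with j_!. By induction it exchanges the two halves of the t-structure.

The category ℬₙ is the Serre quotient of the heart of 𝒦ₙ by the heart of 𝒦ₙ₋₁. So each object of the former has a finite filtration whose pieces either lie in the latter or are intermediate extensions j_{!*}L of simple objects L∈ℬₙ. These intermediate extensions are simple, with endomorphism algebra End(L) [BBD, 1.4.23–26]. Both finiteness claims follow by induction, and End(𝟙)=k.

Under the last hypothesis, 𝒦^{≥0} is closed under ⊗. By duality, so is 𝒦^{≤0}. Hence the heart is closed under tensor products and duals. ∎

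For the rest of the paper, put m_d=max(f(d),f(d+1)) for each odd d≥3.

## 5. Proof of Theorem C

### 5.1. A diagram category

Consider finite sets whose elements, called *legs*, are coloured A, V or V^∨. The dual X^∨ of such a set is obtained by exchanging V and V^∨. A *diagram* on a coloured set is a partition into blocks of three kinds:

- a *cap* consists of one V-leg and one V^∨-leg;
- a *spider* is a nonempty set of A-legs and V-legs;
- a *star* consists of d V-legs, with d≥3 odd, and carries a label in {1,…,m_d}.

The kind of each block is part of the data.

Let Hom(X,Y) have as basis the diagrams on X⊔Y^∨. This is a finite set. Compose by gluing: caps act as wires, and spiders joined along A-legs merge. A spider with no remaining legs is replaced by the scalar t, and a closed wire by 0.

A V^∨-leg occurs only in a cap. Hence a wire leaving a V-leg of a star or spider always ends on the boundary. The composite depends only on the connected components of the glued picture, so composition is associative. Disjoint union makes this a rigid symmetric monoidal category.

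A spider with no A-leg is unchanged by composition. So the diagrams containing a spider with no A-leg and at most two V-legs span a tensor ideal. Let 𝒟 be the quotient. **From now on, such spiders are excluded.**

The powers of A span the partition category with parameter t. Its additive Karoubi envelope is the Karoubi envelope of Perm(𝔖;μₜ), with A=C(Ω) [HS1, §14.6]. The spider with one V-leg and one A-leg is a nonzero morphism ι: V→A.

### 5.2. Factorization

Give V and V^∨ weight 2, and give A weight 3. Write w(X) for the total weight of X.

Let D be a diagram on X⊔Y. A block contained in X or in Y has *cost* 0. For a block meeting both, the cost is:

- 2 for a cap;
- 2·min(a,b) for a star with a legs in X and b legs in Y;
- 2 for a spider one of whose two parts is a single V-leg;
- 3 for any other spider.

Let c_X(D)=c_Y(D) be the total cost. Each block costs at most the weight of either of its parts, so c_X(D)≤w(X). Call D *reduced at X* if equality holds. This means that every block meeting X also meets Y and is one of the following:

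- a cap;
- a star with a minority of its legs in X;
- a spider whose X-part is a single V-leg;
- a spider whose X-part is a single A-leg and whose Y-part is not a single V-leg.

Write Aut(Z) for the group of colour-preserving permutations of Z.

**Lemma 5.1.**

1. *A diagram X→Y that is reduced at both ends is a colour-preserving bijection.*
2. *If D arises by gluing a diagram X→M to a diagram on M⊔Y, then c_X(D)≤w(M).*
3. *Gluing is a bijection from isomorphism classes of triples (Z,δ,ρ) to diagrams D on X⊔Y. Here δ: X→Z is reduced at its target, and ρ is a diagram on Z⊔Y reduced at Z. Moreover, c_X(D)=w(Z), and c_{Y′}(D)=c_{Y′}(ρ) for every Y′⊂Y.*

*Proof.* (1) A star cannot have a minority of its legs on both sides, and the spider with just two V-legs is excluded. So each block is a cap or a spider with two A-legs, joining source to target.

(2) Different blocks of D pass through disjoint sets of legs of M, so we treat one crossing block at a time. A cap uses at least one leg of M. A star sits on one side of M, and each of its legs on the other side uses a separate leg of M. A spider uses legs of total weight at least 3, unless it uses just one wire. In that case one of its two parts is the single V-leg at the end of that wire.

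(3) Factor each block of D as follows.

(i) A block inside X goes into δ, and a block inside Y goes into ρ.

(ii) A crossing cap, a star with a minority in X, or a spider whose X-part is a single V-leg goes into ρ. Its X-legs pass through δ along wires.

(iii) A star with a minority in Y, or a spider whose Y-part is a single V-leg, goes into δ. Its Y-legs pass through ρ along wires.

(iv) Any other crossing spider is split into two spiders joined by one A-leg of Z.

Each crossing block falls under exactly one of (ii)–(iv), because stars have odd size and the spider with just two V-legs is excluded. The resulting δ and ρ are reduced as required, and w(Z)=c_X(D).

Conversely, take any triple and use the list of reduced blocks. A V-leg of Z is joined by a wire of δ to X. A V^∨-leg of Z is joined by a wire of ρ to Y. An A-leg of Z joins two spiders that have no other legs in Z, and neither of their remaining parts is empty or a single V-leg. So gluing creates no closed component and no excluded spider, and it is inverse to (i)–(iv).

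Finally let Y′⊂Y. Cases (i) and (ii) clearly preserve the cost at Y′. In case (iii), that cost is twice the number of legs of the block in Y′, both in D and in ρ. In case (iv), it is 0, 2 or 3 according as the Y′-part is empty, a single V-leg, or neither, again both in D and in ρ. ∎

By (2) and (3), c_X(D) is the least weight of an object through which D factors as a diagram X→Y^∨. Consequently, precomposing with a diagram X₁→X increases neither the cost at the source nor the cost at any Y′⊂Y.

### 5.3. The t-structure

Let 𝒦 be the bounded homotopy category of the additive Karoubi envelope of 𝒟. Identify it with the category of perfect complexes of k-linear presheaves on 𝒟. Let 𝒦ₙ be the thick subcategory generated by the objects of weight at most n. Put

$$\mathcal B_n=\bigoplus_{w(Z)=n}\operatorname{Rep}(\operatorname{Aut}Z),\qquad J(E)=Z\otimes_{k[\operatorname{Aut}Z]}E,$$

where the sum is over isomorphism classes. As char k=0, each ℬₙ is semisimple. We use the regular representations as the family in §4, and index them by Z.

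Let ∇(Z) be the presheaf Hom(−,Z) modulo morphisms factoring through objects of smaller weight. Its value on X has as basis the diagrams X→Z that are reduced at the target.

Filter Hom(−,Y) by cost. By Lemma 5.1(3), the piece of cost c is

$$\bigoplus_{w(Z)=c}\nabla(Z)\otimes_{k[\operatorname{Aut}Z]}k\{\text{diagrams } Z\to Y\text{ reduced at }Z\}.\tag{5.1}$$

The top piece, with c=w(Y), is ∇(Y). Each lower piece is a summand of a finite sum of presheaves ∇(Z) with w(Z)<w(Y). By induction, ∇(Y)∈𝒦_{w(Y)} and (G1) holds.

We have ∇(Z)(X)=0 if w(X)<w(Z). If the weights are equal, ∇(Z)(X) has the bijections X→Z as a basis, by Lemma 5.1(1). This gives (G2). So Lemma 4.1 provides a t-structure. Let 𝒯 be its heart.

**Lemma 5.2.** *∇(X)⊗∇(Y)∈𝒦^{≥0} for all X and Y.*

*Proof.* Fix Z, and consider the functor of two variables

$$\Phi(M,M')=\nabla(Z)(M\otimes M').$$

It has as basis the diagrams on M⊔M′⊔Z^∨ that are reduced at Z^∨. Filter it by c_M+c_{M′}. By the remark after Lemma 5.1, this is a filtration by subfunctors.

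Apply Lemma 5.1(3) first at M and then at M′. Neither step changes the other two costs. So the graded pieces of Φ are finite sums of functors

$$\big(\nabla(X')\boxtimes\nabla(Y')\big)\otimes_{k[\operatorname{Aut}X'\times\operatorname{Aut}Y']}E,$$

where E is spanned by the diagrams on X′⊔Y′⊔Z^∨ that are reduced at all three parts. Each such functor is a summand of a finite sum of copies of ∇(X′)⊠∇(Y′).

Now let P and P′ be bounded complexes in 𝒦^{≤0}. The complex ∇(X′)(P) computes Hom(P,∇(X′)[∗]), so it has no cohomology in negative degrees. The same holds for ∇(Y′)(P′), and hence for the tensor product of these two complexes over k.

The filtration of Φ induces a finite filtration of the total complex Φ(P,P′). It follows that Hom(P⊗P′,∇(Z)[i])=0 for all i<0 and all Z. Thus P⊗P′∈𝒦^{≤0}. Dualizing proves the lemma. ∎

So 𝒯 is pre-Tannakian. By (5.1), every object of 𝒟 lies in 𝒦^{≥0}, and by duality it lies in 𝒯. Hence 𝒟 and Perm(𝔖;μₜ) embed fully faithfully in 𝒯.

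An object of 𝒯 is represented by a bounded complex whose terms are summands of sums of objects of 𝒟. These terms lie in the heart, so the object is H⁰ of that complex, computed in 𝒯. In particular it is a subquotient of the degree 0 term.

The object V is simple. Indeed, its image in ℬ₂ is simple, the heart of 𝒦₁=𝒦₀ consists of sums of copies of 𝟙, and Hom(𝟙,V)=Hom(V,𝟙)=0. So ι: V→A is a monomorphism, and V^∨ is a quotient of A. Therefore every object of 𝒯 is a subquotient of a sum of powers of A. Thus 𝒯 is a weak abelian envelope.

For odd d≥3, the stars give m_d linearly independent maps V^{⊗d}→𝟙. Since 𝟙⊂A and V⊂A,

$$\ell(A^{\otimes(d+1)})\ge\ell(A^{\otimes d})\ge\ell(V^{\otimes d})\ge m_d .$$

This proves Theorem C. ∎

## 6. Proof of Theorem D

Let k be finite. The algebras k[Aut Z] are no longer semisimple, so we use strict polynomial functors instead.

Let ℬₙ be the category of strict polynomial functors in two variables, with finite-dimensional values, of total degree n. For λ∈ℕʳ put S^λ=⊗ᵢSym^{λᵢ}. We use the following standard facts [Do, FS].

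- ℬₙ is the module category of a finite product of tensor products of Schur algebras, and it has finite global dimension.
- Its injectives are summands of sums of functors S^λ⊠S^ν.
- Let P_λ be the λ-weight space of P(kʳ,−). Then P↦P_λ is left adjoint to H↦S^λ⊠H, and both functors are exact.
- Evaluation on a vector space Q identifies Ext groups between polynomial functors of degree h with Ext groups of rational GL(Q)-modules, provided dim Q≥h [FS, Corollary 3.13].

Below, H always denotes a homogeneous polynomial functor, and all groups are algebraic groups.

### 6.1. The triangulated category

For each N put

$$V=k^N,\qquad W=\bigoplus_{d\ge3\text{ odd}}(V^{\otimes d})^{\oplus m_d},\qquad R=\operatorname{Sym}W .$$

The centre of GL(V) grades every rational module, with V in degree 1. Let ℰ_N be the derived category of GL(V)-equivariant R-modules, with the derived tensor product over R. For a graded complex M define

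$$\operatorname{ord}M=\inf\{i+j: H^i(M)_j\ne0\}.$$

The bar complex has terms M⊗R₊^{⊗s}⊗M′[s], and R₊ lies in positive degrees. Hence ord(M⊗_R^L M′)≥ord M+ord M′.

Fix a nonprincipal ultrafilter on the integers N. In the ultraproduct of the ℰ_N, consider the sequences whose order is bounded below. Call a sequence *null* if its order tends to ∞ along the ultrafilter. The null sequences form a thick tensor ideal. Let ℰ be the idempotent completion of the Verdier quotient.

For P∈ℬₙ put JP=R⊗P(V^*,V). This defines an exact functor on Dᵇ(ℬₙ). The module P(V^*,V) lives in degrees between −n and n, so JP has no nonzero maps to null objects. Therefore Hom_ℰ(JP,M[i]) is the ultraproduct of the groups

$$H^i\big(GL(V),\,P(V^*,V)^*\otimes M_N\big).\tag{6.1}$$

Since k is finite, it equals its ultrapower.

Let 𝒦ₙ⊂ℰ be the thick subcategory generated by the JP with deg P≤n, and let 𝒦=⋃𝒦ₙ. By the orthogonality just noted, 𝒦 is equivalent to the corresponding thick subcategory of the ultraproduct, which consists of dualizable objects. The objects JP are closed under tensor products, and J(ℬₙ) is closed under duals. So 𝒦 is a rigid tensor triangulated category, and each 𝒦ₙ is stable under duality.

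### 6.2. The objects ∇

Fix r≥0, and let U=kʳ with its diagonal torus T. Write k_α for the character of weight α∈ℤʳ, and put |α|=Σαᵢ.

For N>r, let St⊂Hom(U,V) be the variety of injective maps. Its complement has codimension at least N−r+1. On St we have the quotient bundle Q=V/U.

The variety St is homogeneous under GL(V)×T, with stabilizer

$$\Pi=L\ltimes\operatorname{Hom}(Q,U),\qquad L=T\times GL(Q).$$

We identify equivariant sheaves on St with their fibres, which are Π-modules. Let z be the central cocharacter of L with weight 1 on U and weight −1 on Q. A finite-dimensional Π-module is filtered by z-weight. The associated graded module is its restriction to L, which is computed by substituting V=U⊕Q.

Every sheaf 𝓕 used below restricts to L as a direct sum of modules k_α⊗H(Q) with α∈ℕʳ. The list of pairs (α,H) does not depend on N, and it is finite in each *degree* e=|α|+deg H. The sheaf is the direct sum of its parts of degree e.

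Write Γ_λ(𝓕) for the part of RΓ(St,𝓕) of T-weight λ. The degree e part of 𝓕 contributes in internal degree e−|λ|. In particular, ord Γ_λ(𝓕)≥−|λ|.

The weight λ part of 𝒪(Hom(U,V))=Sym(U⊗V^*) is S^λ(V^*), read as 0 if λ∉ℕʳ. On a smooth variety, local cohomology of a vector bundle vanishes below the codimension of the support. Hence

$$\text{the cone of } S^\lambda(V^*)\to\Gamma_\lambda(\mathcal O)\text{ lies in cohomological degrees}\ \ge N-r.\tag{6.2}$$

**Lemma 6.1.** *If λ−α∉ℕʳ for every weight α occurring in 𝓕, then Γ_λ(𝓕) is null.*

*Proof.* Only finitely many degrees e and finitely many cohomological degrees can contribute below a given order. So it suffices to show that, for fixed ν∉ℕʳ, H and i, we have HⁱΓ_ν(H(Q))=0 for large N.

The corresponding statement for the trivial bundle H(V) follows from (6.2). The kernel of H(V)→H(Q) is filtered by bundles k_β⊗H′(Q) with β∈ℕʳ and deg H′<deg H. Since ν−β∉ℕʳ, induction on deg H finishes the proof. ∎

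For a subbundle U′⊂V, let W^{U′}⊂W be the subbundle spanned by the pure tensors having more than half of their factors in U′. For λ∈ℕʳ define

$$\nabla(\lambda,H)=\Gamma_\lambda\big(H(Q)\otimes\operatorname{Sym}(W/W^U)\big)\in\mathcal E .$$

Here R acts through its map to Sym(W/W^U). Call |λ|+deg H the *weight* of this object.

Let U₁,U₂⊂U be coordinate subspaces with U₁∩U₂=0. A word in basis vectors cannot have a majority of its letters in both U₁ and U₂. So W^{U₁}⊕W^{U₂} is a subbundle of W^U. Put H=H₁⊗H₂ and

$$\mathcal F=\mathcal H\otimes\operatorname{Sym}\big(W/(W^{U_1}\oplus W^{U_2})\big),\qquad \mathcal H=H_1(V/U_1)\otimes H_2(V/U_2).\tag{6.3}$$

**Lemma 6.2.** *In ℰ, the fibre of the natural map Γ_λ(𝓕)→∇(λ,H) is a finite iterated extension of objects ∇(λ′,H′) of smaller weight.*

*Proof.* Put C=W^U/(W^{U₁}⊕W^{U₂}). Its restriction to L is a sum of modules k_α⊗Q^{⊗b} with |α|>b. Filter 𝓕 by powers of the ideal I generated by C. The quotients are

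$$\mathcal H\otimes\operatorname{Sym}^sC\otimes\operatorname{Sym}(W/W^U),$$

with R acting on the last factor.

By Lemma 6.1 we may discard Iˢ𝓕 for s>|λ|. We may also discard the components of SymˢC of degree greater than 2|λ|, since their weights satisfy |α|>|λ|. What remains of ⊕ₛ𝓗⊗SymˢC has finite rank. Filter it by bundles k_α⊗H′(Q). Such a piece contributes ∇(λ−α,H′) if λ−α∈ℕʳ, and a null object otherwise.

The top quotient is H(Q), with α=0. For a constituent k_α⊗H′(Q), consider the number deg H′−|α|. Every other constituent of 𝓗 has α≠0, and for it this number is deg H−2|α|. Each factor from C lowers the number strictly. So every piece other than the top one satisfies |λ−α|+deg H′<|λ|+deg H. ∎

Take U₁=U₂=0. By (6.2), Γ_λ(𝓕)≅J(S^λ⊠H) in ℰ. We obtain a morphism

$$J(S^\lambda\boxtimes H)\to\nabla(\lambda,H).\tag{6.4}$$

By Lemma 6.2 and induction on the weight n, the target lies in 𝒦ₙ and the cone lies in 𝒦ₙ₋₁. This is (G1) for the family of all Z=S^λ⊠H, with r arbitrary.

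**Lemma 6.3.** *Condition (G2) holds.*

*Proof.* Let n=|λ|+deg H, and let P∈ℬ_{n′} with n′≤n. By Shapiro's lemma, the group (6.1) for the target ∇(λ,H) is Hⁱ(Π,M), where

$$M=P(V^*,V)^*\otimes k_{-\lambda}\otimes H(Q)\otimes\operatorname{Sym}(W/W^U).$$

The constituents of W/W^U are U^{⊗a}⊗Q^{⊗b} with a≤b. Since a+b is odd, in fact a<b. So they have strictly negative z-weight. This is where oddness is used.

It follows that all z-weights of M are at most n′−n. The weight zero part M₀ vanishes if n′<n. If n′=n, then

$$M_0=P(U^*,Q)^*\otimes k_{-\lambda}\otimes H(Q).$$

The coordinate ring of Hom(Q,U) has negative z-weights, apart from the constants. So the weight zero part of the Hochschild complex of Hom(Q,U) with coefficients in M is quasi-isomorphic to M₀. As z is central in L, only this part contributes to L-cohomology. Thus Hⁱ(Π,M)=Hⁱ(L,M₀).

This vanishes for n′<n. For n′=n and N≥r+n it equals

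$$\operatorname{Ext}^i_{GL(Q)}(P_\lambda(Q),H(Q))=\operatorname{Ext}^i_{\mathcal B_n}(P,S^\lambda\boxtimes H).$$

At the base point of St, the map (6.4) is given by the projection S^λ(V^*)⊗H(V)→k_{−λ}⊗H(Q). Hence the map in (G2) evaluates an extension at (U^*,Q) and takes its (−λ)-weight space. This is the displayed isomorphism. ∎

**Lemma 6.4.** *Let U=U₁⊕U₂ and λ=(λ₁,λ₂), and let 𝓕 be as in (6.3). Then ∇(λ₁,H₁)⊗∇(λ₂,H₂)≅Γ_λ(𝓕) in ℰ.*

*Proof.* Let 𝓕ᵢ be the sheaf on Stᵢ⊂Hom(Uᵢ,V) defining ∇(λᵢ,Hᵢ). Let 𝓒 be the bar complex on St₁×St₂, with terms 𝓕₁⊗R₊^{⊗s}⊗𝓕₂. By the Künneth formula, the tensor product in the lemma is the weight λ part of RΓ(St₁×St₂,𝓒).

In degree e, the complex 𝓒 is a bounded complex of vector bundles in cohomological degrees at least −e. The complement of St in St₁×St₂ has codimension at least N−r+1. So the cone of restriction to St lies in cohomological degrees at least N−r−e, and its internal degree is e−|λ|. Its order is therefore at least N−r−|λ|, uniformly in e. Thus the cone is null.

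On St, the sum W^{U₁}⊕W^{U₂} is a subbundle of W. Hence Sym(W/W^{U₁}) and Sym(W/W^{U₂}) are Tor-independent over Sym W. So 𝓒 restricted to St is quasi-isomorphic to 𝓕. ∎

### 6.3. Conclusion

By Lemmas 6.4 and 6.2, a tensor product of two objects ∇ is an iterated extension of objects ∇. Lemma 4.1 therefore shows that the heart 𝒯 is pre-Tannakian over k.

By (6.4) and Lemma 6.2, both Y=R⊗V and Y^∨=R⊗V^* lie in 𝒦^{≥0}. Hence Y∈𝒯. For odd d≥3, the m_d inclusions V^{⊗d}→W give linearly independent maps Y^{⊗d}→𝟙, by (6.1). So ℓ(Y^{⊗d})≥m_d.

Put X=𝟙⊕Y. Both X^{⊗d} and X^{⊗(d+1)} contain Y^{⊗d} as a summand. Hence ℓ(X^{⊗n})≥f(n) for all n≥3. ∎
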